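\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\p}{\partial}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\#$\medskip}
\begin{document}

\title{\bf The Generalized Frankel Conjecture for Hermitian Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract } We determine the universal covers of the compact K\"ahler manifolds that carry a Hermitian metric, K\"ahler or not, of nonnegative orthogonal bisectional curvature. They are exactly the products of $\C^k$ with a rational homogeneous manifold and the products of the disc with a compact Hermitian symmetric space. In particular, a Fano manifold with Griffiths semipositive tangent bundle is rational homogeneous, as conjectured by Ustinovskiy.

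\begin{center}{\large\bf 1. Introduction}\end{center}

By the theorems of Mori \cite{Mori} and Siu--Yau \cite{SY}, the only compact K\"ahler manifold of positive bisectional curvature is $\PP^n$. Mok \cite{Mok} treated the nonnegative case: \emph{the universal cover is a product of a flat space, projective spaces and compact Hermitian symmetric spaces.} Chen \cite{Ch} obtained $\PP^n$ from positive orthogonal bisectional curvature and $c_1>0$. Gu and Zhang \cite{GZ} removed the assumption on $c_1$ (see \cite{FLW} for another proof) and extended Mok's theorem: \emph{for a K\"ahler metric of nonnegative orthogonal bisectional curvature on a compact manifold, the universal cover is as in Mok's theorem, except that the flat factor may be replaced by a factor $Y$ whose holomorphic sectional curvature is negative somewhere.} Here $Y$ is a Riemann surface or a noncompact manifold of dimension at least two.

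Apart from Mori's theorem, these results need the metric itself to be K\"ahler, and their proofs use the K\"ahler--Ricci flow, harmonic maps or Berger's holonomy theorem. We remove this assumption. All manifolds are connected and all metrics are smooth. We write $T$ and $\Omega$ for the holomorphic tangent and cotangent bundles, and $\nabla$ and $R$ for the Chern connection and its curvature.

\head{Definition 1.1} \emph{A Hermitian metric $h$ has nonnegative orthogonal bisectional curvature if $R(\xi,\bar\xi,\eta,\bar\eta)\ge0$ for all orthogonal $\xi,\eta\in T_x$. It is Griffiths semipositive if this holds for all $\xi,\eta\in T_x$.}

\medskip
We shall use the following reformulation. Consider the function $H(p)=h^{i\bar j}p_i\overline{p_j}$ and the Liouville form $\theta=p_i\,dz^i$ on the total space of $\Omega$. Define $p^\sharp$ by $p=\langle\,\cdot\,,p^\sharp\rangle$. Along a holomorphic curve $(z(s),p(s))$ in $\Omega$, with $\xi=z'(s)$, we have
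$$\p_s\p_{\bar s}H=|\nabla_sp|^2+R(\xi,\bar\xi,p^\sharp,\overline{p^\sharp}).\eqno(1.1)$$
The value of $\theta$ on the velocity of this curve is $p(\xi)=\langle\xi,p^\sharp\rangle$. So $h$ is Griffiths semipositive if and only if $H$ is plurisubharmonic, and $h$ has nonnegative orthogonal bisectional curvature if and only if \emph{the Levi form of $H$ is nonnegative on $\ker\theta$}.

\head{Example 1.2} Let $F=G/P$ be a rational homogeneous manifold and $K\subset{\rm Aut}(F)$ a compact subgroup. Let $\{s_\alpha\}$ be an orthonormal basis of $H^0(F,T)$ for a $K$-invariant inner product. Then $H(p)=\sum|p(s_\alpha)|^2$ is plurisubharmonic, so it defines a $K$-invariant Griffiths semipositive metric. Hence the product of $F$ with a complex torus satisfies Definition 1.1. If $F$ is not Hermitian symmetric, then by \cite{GZ} no K\"ahler metric on $F$ does.

Suppose now that $F$ is Hermitian symmetric and $K$ is maximal. For each $x\in F$ there is a vector field $s_x$, of norm independent of $x$, which vanishes at $x$ and has the identity as its derivative there. At covectors over $x$, the differential of the function $p\mapsto p(s_x)$ equals $\theta$. By (1.1) and the Cauchy--Schwarz inequality, $R(\xi,\bar\xi,\eta,\bar\eta)\ge c|\langle\xi,\eta\rangle|^2$ for some $c>0$. Let $\Sigma$ be a compact hyperbolic Riemann surface, scaled so that $R_{1\bar11\bar1}=-c$. If $(\xi_0,\xi)$ and $(\eta_0,\eta)$ are orthogonal on $\Sigma\times F$, then $|\langle\xi_0,\eta_0\rangle|=|\langle\xi,\eta\rangle|$. So $\Sigma\times F$ has nonnegative orthogonal bisectional curvature. The case $F=\PP^n$ is the example in \cite{GZ}.

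\medskip
Campana and Peternell \cite{CP} conjectured that Fano manifolds with nef tangent bundle are rational homogeneous. This is known up to dimension five (see \cite{Kan}), and a recent preprint \cite{OAI} treats dimension six. Ustinovskiy \cite{U1}, \cite[Conjecture 1.3]{U2} proposed the metric version: \emph{a compact Hermitian manifold with Griffiths semipositive curvature and positive first Chern--Ricci form is rational homogeneous.} Using a Hermitian curvature flow, he showed that the manifold is $\PP^n$ if the curvature is positive at one point \cite{U1}, and he described the null directions of the Chern--Ricci form \cite{U2}. As he notes in \cite{U2}, even the existence of one nonzero holomorphic vector field was unknown. J.~Li \cite{Li} has recently obtained a uniformization for Vaisman metrics.

We prove Ustinovskiy's conjecture in all dimensions, under the weaker orthogonal condition, as part of the following classification.

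\head{Theorem 1.3} \emph{Let $M$ be a compact complex manifold of dimension $n\ge2$ which admits a K\"ahler metric. Let $h$ be any Hermitian metric on $M$ with nonnegative orthogonal bisectional curvature. Then $M$ is a holomorphic fibre bundle $\varphi:M\to B$ whose fibre $F$ is rational homogeneous (possibly a point), and $\varphi$ is a Hermitian submersion onto a metric $h_B$. Moreover, one of the following holds:}

(1) \emph{$B$ is a point or an elliptic curve, or $\dim B\ge2$ and $h_B$ is a flat K\"ahler metric. The universal cover $\tilde M$ is biholomorphic to $\C^k\times F$, where $k=\dim B$.}

(2) \emph{$B$ is a curve of genus at least two and $F$ is a Hermitian symmetric space of compact type. The universal cover $\tilde M$ is biholomorphic to $\Delta\times F$, where $\Delta$ is the unit disc.}

\noindent\emph{Conversely, every product in (1) or (2) of dimension at least two is the universal cover of such an $M$.}

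\head{Corollary 1.4} \emph{A Fano manifold $X$ with a Hermitian metric of nonnegative orthogonal bisectional curvature is rational homogeneous. If $X$ has no projective space as a direct factor, then $h^{i\bar j}=\sum c^{\alpha\beta}s_\alpha^i\overline{s_\beta^j}$ for a basis $\{s_\alpha\}$ of $H^0(X,T)$ and a constant Hermitian matrix $(c^{\alpha\beta})$.}

\head{Corollary 1.5} \emph{Let $M$ be a compact K\"ahler manifold of dimension $n\ge2$.}

(i) \emph{$M$ carries a Griffiths semipositive Hermitian metric if and only if $M\cong(\C^k\times F)/\Gamma$. Here $F$ is rational homogeneous, and $\Gamma$ is a discrete, freely acting, cocompact subgroup of $(U(k)\ltimes\C^k)\times K$ for a compact group $K\subset{\rm Aut}(F)$.}

(ii) \emph{If the orthogonal bisectional curvature of a Hermitian metric on $M$ is nonnegative, and positive at one point, then $M\cong\PP^n$.}

(iii) \emph{If the metric $h$ in Theorem 1.3 is K\"ahler, then $\tilde M=\tilde B\times F$ isometrically. So the irreducible noncompact factor $Y$ of dimension at least two allowed in \cite{GZ} never occurs.}

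\medskip
The assumption that $M$ admits some K\"ahler metric cannot be dropped: the function $H=|z|^2|p|^2$ defines a Griffiths semipositive metric on the standard Hopf manifold. We do not prove the Campana--Peternell conjecture itself, since even ample bundles need not have Griffiths semipositive metrics \cite{DX}. Nor do we decide which bundles over $B$ occur under the orthogonal condition alone.

The proof uses no flow. From Mok \cite{Mok} we take the idea that the tangents to minimal rational curves are invariant under holonomy, and we carry it out for the torsion-twisted connection of Ustinovskiy \cite{U1,U2}. Berger's theorem does not apply to this connection. In its place we observe that the inverse metric solves a linear \emph{holomorphic} differential system determined by the holonomy. We then use the integrability of characteristics \cite{GQS,Gab} to show that this system has finite type, unless a projective space splits off. This step is close in spirit to the Cartan--Fubini extension theorem of Hwang--Mok \cite{HM1}.

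Section 2 treats the two extreme cases, in which the canonical bundle is pseudoeffective or the manifold is rationally connected. Section 3 combines them to prove Theorem 1.3 and the corollaries.

\begin{center}{\large\bf 2. Some Results on Non-uniruled and\\ Rationally Connected Manifolds}\end{center}

We begin with a Bochner formula which is linear in $h^{-1}$. Gauduchon metrics were used to test pseudoeffectivity under a curvature assumption by Yang \cite{Ya}, and an integral test that is linear in the unknown metric also appears in \cite{DX}.

\head{Theorem 2.1} \emph{Let $B$ be a compact K\"ahler manifold of dimension $m\ge2$ with $K_B$ pseudoeffective. Then every Hermitian metric $h$ on $B$ of nonnegative orthogonal bisectional curvature is K\"ahler and flat.}

\head{Proof.} By Gauduchon \cite{Gau} there is a function $u$, unique up to a constant, such that $\omega_G=e^u\omega_h$ satisfies $\p\bar\p\omega_G^{m-1}=0$. By Yau \cite{Yau}, after adjusting the constant, there is a K\"ahler metric $g$ with $\omega_g^m=e^{(m-1)u}\omega_h^m$. Let $\hat\nabla$, $\hat R$ and $\rho$ be its connection, curvature and Ricci form, and put $S=\nabla-\hat\nabla$.

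At the centre of normal coordinates for $g$, apply (1.1) to the curve $z=s\xi$ with $p$ constant. We get
$$|p\circ S_\xi|^2+R(\xi,\bar\xi,p^\sharp,\overline{p^\sharp})
=\big(\hat\nabla_k\hat\nabla_{\bar l}h^{i\bar j}+\hat R_{k\bar lj\bar b}h^{i\bar b}\big)\xi^k\overline{\xi^l}p_i\overline{p_j}.\eqno(2.1)$$
Average over all $g$-unit $\xi$ and $p$ with $p(\xi)=0$, and let $\Phi\ge0$ be the average of the left side. By unitary invariance the average of $\xi^k\overline{\xi^l}p_i\overline{p_j}$ is a combination of $\delta_{kl}\delta_{ij}$ and $\delta_{ki}\delta_{lj}$. Taking traces shows that it equals
$$\frac{m\delta_{kl}\delta_{ij}-\delta_{ki}\delta_{lj}}{m(m^2-1)}.$$
Both derivative terms so obtained are divergences for $g$, and both curvature terms are multiples of ${\rm tr}_h\rho$. Hence
$$\int_B\Phi\,\omega_g^m=\frac1{m(m+1)}\int_B({\rm tr}_h\rho)\,\omega_g^m=\frac1{m+1}\int_B\rho\wedge\omega_G^{m-1}.$$
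Since $K_B$ is pseudoeffective, some current $\Theta=-\rho+\sqrt{-1}\p\bar\p\psi$ is nonnegative. The last integral equals $-\int\Theta\wedge\omega_G^{m-1}\le0$. Therefore $\Phi=0$ and $\Theta=0$. In particular $c_1(B)=0$ in real cohomology, and both terms on the left of (2.1) vanish whenever $p(\xi)=0$.

The vanishing of the first term means that $S_\xi\eta\in\C\xi$, so $S_\xi\eta=\beta(\eta)\xi$ for a $(1,0)$-form $\beta$. Taking the trace in $\eta$ gives $\beta=\p\log(\det h/\det g)=-(m-1)\p u$. As $\hat\nabla$ is torsion free,
$$\p_ih_{j\bar l}-\p_jh_{i\bar l}=\beta_jh_{i\bar l}-\beta_ih_{j\bar l}.$$
This says that $e^{-(m-1)u}h$ is K\"ahler. By the uniqueness in Gauduchon's theorem, $u$ is constant, so $h$ is K\"ahler.

The vanishing of the second term says that $h$ has zero orthogonal bisectional curvature. The same averaging, now for $h$, shows that its scalar curvature is zero. Its Ricci form is then harmonic and exact, hence zero. In any unitary frame, $R_{1\bar11\bar1}={\rm Ric}_{1\bar1}-\sum_{j>1}R_{1\bar1j\bar j}=0$. So $h$ is flat.\done

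We turn to rational curves. In local holomorphic coordinates put
$$v^j=h^{i\bar j}\p_i,\qquad 1\le j\le n.$$
These smooth fields form a frame of $T$, and $\nabla_\xi v^j=0$ for every $(1,0)$-vector $\xi$. In the rest of this section the curvature enters only through the following property.

\medskip\noindent{\bf (P)} \emph{For every holomorphic map $f:\PP^1\to M$, every $p\in H^0(\PP^1,f^*\Omega)$ satisfies $\nabla p=0$. Equivalently, $\p_s(h^{i\bar j}p_i)=0$ for all $j$.}

\head{Lemma 2.2} (a) \emph{Nonnegative orthogonal bisectional curvature implies {\rm(P)}.}

(b) \emph{Under {\rm(P)}, every rational curve is free: $f^*T\cong A\oplus\cO^q$, where $A$ is ample and is the annihilator of $H^0(f^*\Omega)$.}

(c) \emph{Suppose $M=Y\times Z$ and $z\in Z$. Restrict $H$ to the covectors of $Y\times\{z\}$, extended by zero on $T_Z$. The resulting metric on $Y$ inherits {\rm(P)}, and it inherits the nonnegativity of the orthogonal bisectional curvature.}

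\head{Proof.} (a) The holomorphic $1$-form $p(df)$ on $\PP^1$ is zero. So both terms on the right of (1.1) are nonnegative. Thus $H(p)$ is subharmonic, hence constant, and both terms vanish.

(b) A nonzero parallel section has no zeros, so $f^*\Omega$ has no summand of positive degree.

(c) The first assertion follows from the coordinate form of (P). The second holds because the embedding $\Omega_Y\to\Omega_M$ pulls back $\theta$ to $\theta$.\done

Write $\nabla_{\p_i}\p_j=\Gamma^k_{ij}\p_k$. The \emph{torsion-twisted connection} $\nabla^T$ on $T$ is defined by $\nabla^T_{\p_j}\p_i=\Gamma_{ij}^k\p_k$ and $(\nabla^T)^{0,1}=\bar\p$. For smooth $(1,0)$-fields we have $\nabla^T_v\xi=\nabla_\xi v+[v,\xi]$. In particular
$$\nabla^T_{v^j}\xi=[v^j,\xi].\eqno(2.2)$$
We call a tensor, or a subset of a tensor bundle, \emph{invariant} if it is preserved by $\nabla^T$-parallel transport. Invariant complex subbundles are holomorphic, and their sums and intersections are again invariant subbundles. Let $\fh_x\subset{\rm End}(T_x)$ be the complex span of the holonomy algebra of $\nabla^T$ at $x$. These spaces form an invariant subbundle $\fh$.

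\head{Lemma 2.3} \emph{Let $(M,h)$ be a compact Hermitian manifold.}

(a) \emph{If $U,V\subset T$ are invariant subbundles, then the tensor $L:U\otimes V\to T/(U+V)$ induced by the Lie bracket is invariant. So the integrable distribution generated by invariant subbundles is an invariant subbundle.}

(b) \emph{Let $Z$ be an irreducible closed analytic subset of the total space of $T$. Suppose that, at a dense set of regular points, its tangent space contains the horizontal space of $\nabla^T$. Then $Z$ is invariant.}

\head{Proof.} (a) The tensor $L$ is holomorphic, so $\nabla^TL$ has no $(0,1)$-part. By (2.2) and the Jacobi identity, $\nabla^T_{v^j}L=0$ for every $j$. Hence $U+V+[U,V]$ is an invariant subbundle, and we may iterate.

(b) Parallel transport along a smooth path is given by the flow $\Phi_t$, $0\le t\le1$, of the horizontal lift of a time-dependent vector field on $M$. By continuity this lift is tangent to $Z$ at all regular points. Let $d=\dim_\C Z$. The set $\bigcup_t\Phi_t^{-1}(Z_{\rm sing})$ lies in a countable union of smooth images of manifolds of real dimension at most $2d-1$. So it has zero $2d$-dimensional measure. The trajectory of any other point of $Z$ stays in $Z$, because the set of times it spends in $Z$ is both closed and open. Such points are dense in $Z$, so $\Phi_t(Z)\subset Z$.\done

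The next result replaces Berger's theorem. It requires no curvature assumption. For $w\in T_x$ and $\lambda\in\Omega_x$, we write $w\otimes\lambda$ for the endomorphism $\xi\mapsto\lambda(\xi)w$.

\head{Proposition 2.4} \emph{Let $(X,h)$ be a simply connected Hermitian manifold. Then at least one of the following holds.}

(i) \emph{There are finitely many global holomorphic vector fields $s_\alpha,t_\alpha$ with $h^{i\bar j}=\sum_\alpha s_\alpha^i\overline{t_\alpha^j}$. In particular $T$ is globally generated.}

(ii) \emph{There is an irreducible closed analytic subset $W\subset\Omega$, not contained in the zero section, with two properties. First, for each $\lambda\in W\cap\Omega_x$ there is $w\ne0$ with $w\otimes\lambda\in\fh_x$. Second, if $W$ annihilates two local holomorphic vector fields, then it annihilates their bracket.}

\head{Proof.} For a section $v$ of $T$, regard $\xi\mapsto\nabla_\xi v$ as an endomorphism $\nabla v$ of $T$. Put $Q={\rm End}(T)/\fh$ and
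$$\mathcal Pv=\nabla v\ \bmod\fh .$$
In coordinates, $\nabla v=(\p_iv^k)+\sum_jv^j\Gamma_j$, where in this formula $v^j$ denotes the $j$-th component of $v$ and $\Gamma_j$ is the matrix $(\Gamma_{ij}^k)_{k,i}$. Now $\sum\Gamma_jdz^j$ is the connection form of $\nabla^T$, so the matrices $-\p_{\bar l}\Gamma_j$ are the $(1,1)$-components of its curvature. They lie in $\fh$ by the Ambrose--Singer theorem. Hence $\Gamma_j\bmod\fh$ is a holomorphic section of $Q$. Thus $\mathcal P:T\to Q$ is a differential operator with \emph{holomorphic} coefficients. Its symbol at $\lambda$ is $w\mapsto w\otimes\lambda\bmod\fh$, and each field $h^{i\bar j}\p_i$ is a smooth solution of $\mathcal Pv=0$.

Let $\cD$ be the sheaf of holomorphic differential operators. Let $\cM$ be the cokernel of the map $\cD\otimes_\cO Q^*\to\cD\otimes_\cO\Omega$ defined by $\mathcal P$. It is a coherent $\cD$-module. The smooth solutions of $\mathcal Pv=0$ correspond bijectively to the $\cD$-linear maps $\cM\to C^\infty$. The characteristic variety ${\rm Ch}(\cM)\subset\Omega$ lies in the set where the symbol is not injective. We use two standard theorems on coherent $\cD$-modules (see \cite{Kas,Gab}):
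\begin{itemize}
\item The ideal of functions vanishing on ${\rm Ch}(\cM)$ is closed under the Poisson bracket.
\item If ${\rm Ch}(\cM)$ lies in the zero section, then $\cM$ is a vector bundle with a flat holomorphic connection.
\end{itemize}

Suppose that an irreducible component $W$ of ${\rm Ch}(\cM)$ is not contained in the zero section. It agrees with ${\rm Ch}(\cM)$ near its general points, so its ideal is also closed under the Poisson bracket. On the fibrewise linear functions given by vector fields, this bracket is the Lie bracket up to sign. So (ii) holds.

Otherwise $\cM\cong\cO^N$ as a $\cD$-module, because $X$ is simply connected. The components of $\Omega\to\cM\cong\cO^N$ are global holomorphic vector fields $s_1,\dots,s_N$. A $\cD$-linear map $\cO\to C^\infty$ is given by an antiholomorphic function. So each smooth local solution is uniquely a combination of the $s_\alpha$ with antiholomorphic coefficients. In particular $h^{i\bar j}\p_i=\sum_\alpha\overline{t_\alpha^j}s_\alpha$ with $t^j_\alpha$ holomorphic. Under a change of coordinates the left side transforms by the conjugate Jacobian. By uniqueness, the fields $t_\alpha=t_\alpha^j\p_j$ are therefore globally defined. This is (i).\done

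In the next proof and in Section 3 we use a result of H\"oring \cite[\S2]{Ho}.

\medskip\noindent{\bf (H)} \emph{On a compact K\"ahler manifold, an integrable holomorphic subbundle of $T$ with one compact rationally connected leaf is the relative tangent bundle of a holomorphic submersion, all of whose fibres are rationally connected.}

\head{Theorem 2.5} \emph{Let $X$ be a rationally connected projective manifold with a Hermitian metric satisfying {\rm(P)}. Then $X$ is rational homogeneous. If $X$ is not of the form $Y\times\PP^k$ with $k\ge1$ and $\dim Y\ge0$, then alternative {\rm(i)} of Proposition 2.4 holds.}

\head{Proof.} Recall that $X$ is simply connected. Call a rational curve indecomposable if its numerical class is not a sum of two or more classes of rational curves. By induction on the degree, the class of every rational curve is a sum of classes of indecomposable ones. Choose indecomposable curves whose classes form a basis of the span of all rational curves. Let $\mathcal K_1,\dots,\mathcal K_r$ be the components of the normalized space of rational curves that contain them. Each $\mathcal K_i$ is proper, since its members cannot break, and consists of free curves by Lemma 2.2.

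Let $\mathcal H_i\subset{\rm Hom}(\PP^1,X)$ be the smooth irreducible variety of parametrized members of $\mathcal K_i$. Let $\cC_i\subset T$ be the closure of $\{f'(0):f\in\mathcal H_i\}$. We need the following facts.
\begin{itemize}
\item The evaluation map from the universal family over $\mathcal K_i$ to $X$ is smooth and proper \cite[II.2--3]{Ko}. As $X$ is simply connected, its fibres $\mathcal K_{i,x}$ are connected projective manifolds.
\item For general $x$, the tangent map $\tau:\mathcal K_{i,x}\to\PP(T_x)$ is a finite morphism and is the normalization of its image $\PP(\cC_{i,x})$ \cite{Ke,HM2}. Here $\PP$ denotes the space of lines.
\item If $\cC_{i,x}$ is a linear space of dimension $k$ for general $x$, then a Zariski open subset of $X$ is a $\PP^k$-bundle, and the members of $\mathcal K_i$ meeting it are lines in the fibres (Araujo; see \cite[Theorem 2.6]{ADK}).
\end{itemize}

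\head{Claim 1.} \emph{Each $\cC_i$ is invariant. Hence its fibrewise span $V_i$ is an invariant subbundle.}

\medskip
Consider the map $t:\mathcal H_i\to T$, $t(f)=f'(0)$. A tangent vector at $f$ is a section $\eta\in H^0(f^*T)$, and it comes from a family $f_\varepsilon$. By the definition of $\nabla^T$,
$$\nabla^T_\varepsilon\p_sf=\nabla_s\p_\varepsilon f.$$
So $dt(\eta)$ projects to $\eta(0)$, and its vertical part with respect to $\nabla^T$ is $\nabla_s\eta(0)$.

Given a vector at $f(0)$, choose a section $\eta_1$ with this value. For $p\in H^0(f^*\Omega)$ the function $p(\eta_1)$ is constant. By (P), $p(\nabla_s\eta_1)=0$. Thus $\nabla_s\eta_1(0)$ lies in the ample part $A$ of $f^*T$. There is a section $\eta_2$ of $A$ which vanishes at $0$ and has this derivative there. Then $dt(\eta_1-\eta_2)$ is the horizontal lift of the given vector. So the image of $dt$ contains the horizontal space at every $f$, and Lemma 2.3(b) proves Claim 1.

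\head{Claim 2.} \emph{An integrable holomorphic subbundle $E\subset T$ that contains $V_1,\dots,V_r$ is equal to $T$.}

\medskip
The members of each $\mathcal K_i$ lie in leaves of $E$, and $T/E$ has a flat connection along the leaves. So $\det(T/E)$ has degree zero on them, and hence on every rational curve. On a very free curve, $T/E$ is a quotient of an ample bundle. Therefore $T/E=0$.

\head{Claim 3.} \emph{Suppose $w\otimes\lambda\in\fh_x$, where $w\ne0$ and $\lambda|_{V_i}\neq0$. Then $w\in V_{i,x}$, and $V_i$ is the relative tangent bundle of a submersion with general fibre $\PP^k$. Moreover, $V_i$ has no nonzero proper integrable holomorphic subbundle.}

\medskip
By parallel transport we may assume that $x$ is general. The irreducible cone $\cC=\cC_{i,x}$ is preserved by the holonomy group. Its stabilizer is a complex algebraic group, so $\exp(c\,w\otimes\lambda)$ preserves $\cC$ for all $c\in\C$. Thus $\xi+\C w\subset\cC$ for every $\xi\in\cC$ with $\lambda(\xi)\ne0$. Such $\xi$ are dense in $\cC$. Hence $\cC+\C w=\cC$, and in particular $w\in\cC$.

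We show that $\cC$ is linear. Let $m=\dim\PP(\cC)$. If $m\le1$, then $\PP(\cC)$ is a point or a line. Let $m\ge2$, and let $\ell$ be a general linear form on $T_x$. The group $\exp(c\,w\otimes\ell)$ acts nontrivially on $\PP(\cC)$ and fixes the hyperplane $\{\ell=0\}$ pointwise. The action lifts to the normalization $\mathcal K_{i,x}$. Since $\tau$ is finite, it gives a nonzero vector field that vanishes on the divisor $\tau^*\{\ell=0\}$, which is reduced by Bertini's theorem. Wahl's theorem \cite{Wa} states that if $\mathcal L$ is ample on a projective manifold of dimension $m\ge2$ and $H^0(T\otimes\mathcal L^{-1})\ne0$, then the manifold is $\PP^m$ and $\mathcal L=\cO(1)$. So $\tau$ is a linear map and $\cC=V_{i,x}$.

By Araujo's theorem, $V_i$ is the relative tangent bundle of a $\PP^k$-bundle on a Zariski open set. So $V_i$ is integrable and (H) applies.

Finally, a nonzero proper integrable subbundle of $V_i$ would restrict to an integrable subbundle $S\subset T_{\PP^k}$ of codimension $q$ with $0<q<k$. Bott's vanishing theorem \cite{B2} gives $c_1(T_{\PP^k}/S)^{q+1}=0$. This is impossible, since $\det(T_{\PP^k}/S)$ is ample. Claim 3 is proved.

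\head{Claim 4.} \emph{If alternative {\rm(ii)} of Proposition 2.4 holds, then $X\cong Y\times\PP^k$ with $k\ge1$.}

\medskip
Let $J$ be the set of indices $j$ such that $W$ annihilates $V_j$. Let $E$ be the integrable distribution generated by the $V_j$ with $j\in J$, where $E=0$ if $J$ is empty. It is an invariant subbundle by Lemma 2.3(a), and $W$ annihilates it. Hence $E\ne T$, and by Claim 2 some index lies outside $J$.

Since $W$ is irreducible, there is $\lambda\in W$, say over $x$, with $\lambda|_{V_i}\ne0$ for all $i\notin J$. Choose $w\ne0$ with $w\otimes\lambda\in\fh_x$. Claim 3 applies to every $i\notin J$. The intersection of two such bundles $V_i$ is an invariant integrable subbundle containing $w$. So they all coincide; call this bundle $V$. The invariant integrable subbundle $E\cap V$ differs from $V$, because $\lambda$ annihilates $E$ but not $V$. So $E\cap V=0$.

Let $L:E\otimes V\to T/(E+V)$ be the bracket, and put
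$$S=\{b\in V:\ L(a,b)=0\mbox{ for all }a\in E\}.$$
By Lemma 2.3(a), $S$ is an invariant subbundle and $\fh_x$ annihilates $L_x$. The endomorphism $w\otimes\lambda$ is zero on $E$ and induces zero on $T/(E+V)$. Therefore
$$\lambda(b)\,L(a,w)=0\qquad\mbox{for all }a\in E_x,\ b\in V_x.$$
It follows that $w\in S$, so $S\ne0$. Next, local sections $b,b'$ of $S$ preserve $E+V$ under the Lie bracket. By the Jacobi identity so does $[b,b']$, which is a section of $V$. Thus $S$ is integrable, and Claim 3 gives $S=V$.

We have shown that $L=0$, so $E+V$ is integrable. It contains every $V_i$, and Claim 2 gives $T=E\oplus V$. Now $V=T_{X/Y}$ for a proper submersion $X\to Y$ with general fibre $\PP^k$, and $E$ is a flat holomorphic connection for it. The base $Y$ is simply connected because $X$ is. Ehresmann's theorem gives $X\cong Y\times\PP^k$. Claim 4 is proved.

\medskip
We conclude by induction on the dimension. If $X\cong Y\times\PP^k$ with $k\ge1$, then $Y$ is rationally connected and inherits (P) by Lemma 2.2(c). So $Y$ and $X$ are rational homogeneous. Otherwise, by Claim 4, alternative (i) holds and $X$ is homogeneous. A simply connected homogeneous projective manifold is rational homogeneous by the Borel--Remmert theorem.\done

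\head{Proof of Corollary 1.4.} Fano manifolds are rationally connected \cite[V.2.13]{Ko}. Apply Lemma 2.2 and Theorem 2.5. In alternative (i), expand $s_\alpha$ and $t_\alpha$ in a basis of $H^0(X,T)$ and take the Hermitian part of the coefficient matrix.\done

\begin{center}{\large\bf 3. The Proof of the Main Theorem}\end{center}

\head{Proof of Theorem 1.3.} The converse statement is Example 1.2. For the classification we use two further results.
\begin{itemize}
\item A compact K\"ahler manifold has a dominant meromorphic map onto a non-uniruled compact manifold which, on a dense Zariski open set, is a proper submersion with rationally connected projective fibres \cite{Ca,GHS}. This is the rational quotient.
\item A compact K\"ahler manifold which is not uniruled has pseudoeffective canonical bundle. This is proved in \cite{BDPP} for projective manifolds and by Ou \cite{Ou} in general. We need \cite{Ou} only when the base $B$ below is not projective.
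\end{itemize}
Let $\varphi^\circ:M^\circ\to B^\circ$ be the submersion given by the rational quotient of $M$. By Lemma 2.2, $h$ satisfies (P). The use of (H) in the following claim is modelled on Matsumura \cite{Ma}.

\head{Claim 1.} \emph{The map $\varphi^\circ$ extends to a submersion $\varphi:M\to B$ with rationally connected fibres onto a non-uniruled compact K\"ahler manifold. It is a Hermitian submersion onto a metric $h_B$ of nonnegative orthogonal bisectional curvature.}

\medskip
Let $u$ be the pull-back of a local holomorphic function on $B^\circ$. By (P), $du$ is $\nabla$-parallel along every rational curve in a fibre. The tangents to these curves span the tangent space of the fibre at its general points. So
$$\nabla_\xi\,du=0\qquad\mbox{for every vertical }\xi.\eqno(3.1)$$
For a vertical field $\xi$, equations (2.2) and (3.1) give
$$du(\nabla^T_{v^j}\xi)=v^j(\xi u)-\xi(v^ju)=-(\nabla_\xi du)(v^j)=0.$$
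Thus the holomorphic subbundle $T_{M^\circ/B^\circ}$ is invariant over $M^\circ$. Its closure in $T$ is an irreducible analytic set, since $\varphi^\circ$ is meromorphic on $M$. By Lemma 2.3(b) the closure is invariant. It is therefore a holomorphic subbundle, and it is integrable by continuity. Now (H) gives $\varphi$.

The base $B$ is bimeromorphic to the base of the rational quotient, so it is not uniruled. If $\omega$ is a K\"ahler form on $M$ and $d$ is the fibre dimension, then $\varphi_*(\omega^{d+1})$ is a K\"ahler form on $B$.

By continuity (3.1) holds on all of $M$. So $H(\varphi^*p)$ is constant along the fibres for $p\in\Omega_B$, and it defines a Hermitian metric $h_B$. A local holomorphic section of $\varphi$ lifts any germ of curve in $\Omega_B$ to $\Omega_M$, without changing the values of $H$ or $\theta$. Hence $h_B$ has nonnegative orthogonal bisectional curvature. Claim 1 is proved.

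\head{Claim 2.} \emph{The map $\varphi$ is a holomorphic fibre bundle with rational homogeneous fibre $F$.}

\medskip
Let $F$ be any fibre, with the induced metric, and let $f:\PP^1\to F$ be holomorphic. We have an exact sequence
$$0\to\cO^{\dim B}\to f^*\Omega_M\to f^*\Omega_F\to0 .$$
By (P) the subbundle is $\nabla$-parallel, so the Chern connection of the quotient is the induced connection. Since $H^1(\PP^1,\cO)=0$, every holomorphic section of the quotient lifts to $f^*\Omega_M$, and is therefore parallel. So $F$ satisfies (P), and it is rational homogeneous by Theorem 2.5. By Bott \cite{B1} we have $H^1(F,T_F)=0$ for every fibre. Hence the family is locally trivial, and Claim 2 is proved.

\medskip
The structure group ${\rm Aut}(F)$ is a complex Lie group. By Grauert's Oka principle \cite{Gr}, the bundle becomes trivial over the universal cover $\tilde B$ whenever $\tilde B$ is Stein and contractible. In that case $\tilde M\cong\tilde B\times F$, because $F$ is simply connected. Since $B$ is not uniruled, there are three cases.

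\head{Case 1.} \emph{$B$ is a point or an elliptic curve.} Then (1) holds.

\head{Case 2.} \emph{$\dim B\ge2$.} Here $K_B$ is pseudoeffective, so $h_B$ is K\"ahler and flat by Theorem 2.1. Thus $\tilde B=\C^k$ and (1) holds.

\head{Case 3.} \emph{$B$ is a curve of genus at least two.} Then $\tilde M\cong\Delta\times F$, and it remains to show that $F$ is Hermitian symmetric.

Suppose that it is not. Write $F=F'\times F''$, where $F'=G/P$ is not Hermitian symmetric and $G={\rm Aut}^0(F')$ is simple. Then $F'$ has no projective space as a direct factor. Put $\fg=H^0(F',T)$, and let $\mu:\Omega_{F'}\to\fg^*$ be the moment map, $\mu(p)(s)=p(s)$.

\head{Claim 3.} \emph{There are $(1,0)$-vectors $\zeta_\varepsilon$ tangent to $\Omega_{F'}$ at points $p_\varepsilon$ such that $\theta(\zeta_\varepsilon)=1$, while $\mu(p_\varepsilon)\to0$ and $d\mu(\zeta_\varepsilon)\to0$ as $\varepsilon\to0$.}

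\medskip
Let $\fu$ be the nilradical of the Lie algebra of $P$. Its roots are the positive roots which involve a marked simple root. We first find roots $\beta_1,\beta_2$ of $\fu$ such that
$$\gamma=\beta_1+\beta_2\mbox{ is a root, and }\beta_1-\beta_2\mbox{ is not a root.}\eqno(3.2)$$
We use Bourbaki's numbering.
\begin{itemize}
\item Suppose two simple roots are marked. Let $\beta_1$ be one of them, and let $\beta_2$ be the sum of the remaining simple roots on the path that joins them in the Dynkin diagram. Then $\beta_1-\beta_2$ has coefficients of both signs.
\item Suppose that one simple root $\alpha$ is marked and that it is long (all roots count as long in types $A$, $D$, $E$). The algebra $\fu$ is not abelian, since $F'$ is not Hermitian symmetric. It is generated by its part $\fg_1$ of degree one, and $\fg_1$ is generated by $e_\alpha$ as a module over the Levi factor. Hence $[e_\alpha,\fg_1]\ne0$, so $\alpha+\beta$ is a root for some root $\beta$ of $\fu$. From $|\alpha+\beta|\le|\alpha|$ and the parallelogram law we get $|\alpha-\beta|>|\alpha|$. Take $\beta_1=\alpha$ and $\beta_2=\beta$.
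\item Suppose that one simple root is marked and that it is short. The pairs $(B_l,\alpha_l)$, $(C_l,\alpha_1)$ and $(G_2,\alpha_1)$ give a spinor variety, $\PP^{2l-1}$ and the five-dimensional quadric. These are Hermitian symmetric, so they do not occur. For $(C_l,\alpha_k)$ with $2\le k<l$, take $\beta_1=\epsilon_1-\epsilon_l$ and $\beta_2=\epsilon_2+\epsilon_l$. For $(F_4,\alpha_3)$ and $(F_4,\alpha_4)$, take $\beta_1=\alpha_1+2\alpha_2+2\alpha_3+\alpha_4$ and $\beta_2=\alpha_3+\alpha_4$. Their sum is $\epsilon_1$ and their difference is $\epsilon_2+\epsilon_3-\epsilon_4$.
\end{itemize}

Identify $\fg^*$ with $\fg$ by the Killing form $\kappa$. The cotangent space of $F'$ at the base point is then $\fu$, and $\mu(g\cdot p)={\rm Ad}(g)p$. For $\xi\in\fg$ and $p,q\in\fu$, the velocity $\zeta$ of the curve $z\mapsto\exp(z\xi)\cdot(p+zq)$ at $z=0$ satisfies
$$\theta(\zeta)=\kappa(p,\xi),\qquad d\mu(\zeta)=[\xi,p]+q.$$
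Normalize the root vectors by $\kappa(e_\beta,e_{-\beta})=1$, so that $[e_\beta,e_{-\beta}]$ depends linearly on $\beta$. Take
$$\xi=\varepsilon^{-2}(e_{-\beta_1}+e_{-\beta_2})-\varepsilon^{-1}e_{-\gamma},\qquad
p=\varepsilon^2(e_{\beta_1}+e_{\beta_2})+\varepsilon e_\gamma,$$
$$q=-\varepsilon^{-1}[e_{-\beta_1}+e_{-\beta_2},e_\gamma]\in\fu .$$
Then $\kappa(p,\xi)=2-1=1$. By (3.2), the Cartan components of $[\xi,p]$ cancel and $[e_{-\beta_1},e_{\beta_2}]=[e_{-\beta_2},e_{\beta_1}]=0$. So
$$[\xi,p]+q=-\varepsilon[e_{-\gamma},e_{\beta_1}+e_{\beta_2}]\longrightarrow0.$$
Since also $p\to0$, Claim 3 is proved.

\medskip
Trivialize $\varphi$ over a disc $U\subset B$ with coordinate $b$, and fix a point of $F''$. By Lemma 2.2(c), $H$ restricts to a metric of nonnegative orthogonal bisectional curvature on $U\times F'$. Write covectors as $p_0\,db+p$ with $p\in\Omega_{F'}$. Then
$$H=a(b)|p_0|^2+2{\rm Re}\big(p(y_b)\overline{p_0}\big)+H_b(p).$$
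Here $a=|db|^2_{h_B}$, and $y_b$ is the vector field on $F'$ with components $h^{i\bar0}$. By (3.1), $\p_\xi h^{0\bar i}=0$ for every vertical $\xi$, so $y_b$ is holomorphic. By Lemma 2.2(c) and Theorem 2.5, $H_b(p)$ is a Hermitian form in $\mu(p)$. Consequently
$$H=\hat H\big(b,p_0,\mu(p)\big),\qquad \hat H(b,p_0,0)=a(b)|p_0|^2,$$
for a function $\hat H$ on $U\times\C\times\fg^*$ which is a Hermitian form in $(p_0,\mu)$. Its coefficients are smooth in $b$, because they are fixed linear combinations of the values of $H$ at finitely many covectors.

Fix $b\in U$ and $p_0,c\in\C$. At the point $(b,p_0,p_\varepsilon)$, the vector $\p_b+c\,\p_{p_0}-p_0\zeta_\varepsilon$ lies in $\ker\theta$. So the Levi form of $\hat H$ at $(b,p_0,\mu(p_\varepsilon))$ is nonnegative on the vector $(1,c,-p_0\,d\mu(\zeta_\varepsilon))$. Letting $\varepsilon\to0$, we find that $a(b)|p_0|^2$ is plurisubharmonic. By (1.1), $h_B$ has nonnegative curvature on $U$. As $U$ was arbitrary, this contradicts the Gauss--Bonnet theorem.

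Hence $F$ is Hermitian symmetric and (2) holds. The proof of Theorem 1.3 is complete.\done

\head{Proof of Corollary 1.5.} (i) On a quotient of the stated form, the product of the flat metric and the $K$-invariant metric of Example 1.2 descends. Conversely, Griffiths semipositivity gives a semipositive representative of $c_1(M)$. By \cite{Yau}, $M$ has a K\"ahler metric of nonnegative Ricci curvature. By the Cheeger--Gromoll theorem \cite{CG}, its universal cover is holomorphically isometric to $\C^k\times N$ with $N$ compact, and the deck transformations are products of holomorphic isometries of the factors. Compare this with Theorem 1.3. In both descriptions of $\tilde M$, the slices are the maximal compact connected analytic subsets. So $N\cong F$, and we take for $K$ the group of holomorphic isometries of $N$.

(ii) The curvature is positive near some point $x$. Let $f$ be a rational curve through $x$. By the proof of Lemma 2.2(a), a nonzero $p\in H^0(f^*\Omega)$ would be nowhere zero and would satisfy $R(f',\overline{f'},p^\sharp,\overline{p^\sharp})=0$ with $f'\perp p^\sharp$. This is impossible near $x$, so $f^*T$ is ample. The fibre $F$ is not a point, since $h$ is not flat. It therefore contains a rational curve through $x$, and this forces $\dim B=0$. Mori's theorem, in the form \cite[V.3.2]{Ko}, says that a Fano manifold is $\PP^n$ if $f^*T$ is ample for all rational curves through a general point. So $M\cong\PP^n$.

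(iii) If $h$ is K\"ahler, then $\nabla^T=\nabla$ is the Levi-Civita connection. The proof of Claim 1 above shows that $T_{M/B}$ is parallel. By de Rham's theorem, $\tilde M=\tilde B\times F$ isometrically, and $\tilde B$ is either flat or a Riemann surface.\done

\end{document}
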